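# The Johansson–Kahn–Vu conjecture and hitting times for factors in random hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the threshold for an $F$-factor in the random graph for every fixed graph $F$, proving a 2008 conjecture of Johansson, Kahn and Vu. If every vertex of $F$ lies in a subgraph of maximum 1-density, we show that with high probability the random graph process has an $F$-factor as soon as every vertex lies in a copy of $F$, and we determine this time asymptotically. For every other $F$ this hitting time statement fails, but the threshold is still sharp. All results hold for uniform hypergraphs. The proof does not use Kahn's solution of Shamir's problem, and gives a short new proof of it.

## 1. Introduction

Fix $k\ge2$ and a $k$-uniform hypergraph $F$ with $r$ vertices and $f\ge1$ edges. An *$F$-matching* is a family of vertex-disjoint copies of $F$. An *$F$-factor* is an $F$-matching that covers every vertex. We always assume $r\mid n$, and "whp" means with probability tending to $1$.

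Give the $k$-subsets of $V=[n]$ independent uniform labels in $[0,1]$, and let $G_q$ consist of those with label at most $q$. Then $(G_q)$ is the random hypergraph process, and $G_q$ is $G(n,q)$ when $k=2$. Put
$$\tau_{\rm fac}=\min\{q: G_q\text{ has an $F$-factor}\},\qquad 
\tau_{\rm cov}=\min\{q:\text{every vertex of $G_q$ lies in a copy of }F\}.$$
Clearly $\tau_{\rm cov}\le\tau_{\rm fac}$.

For $S\subseteq V(F)$, let $e(S)$ be the number of edges inside $S$, and let
$$m=\max_{|S|\ge2}\frac{e(S)}{|S|-1}.$$
Call $S$ *tight* if it attains this maximum. The hypergraph $F$ is *strictly 1-balanced* if $V(F)$ is the only tight set. It is *vertex-balanced* if every vertex lies in a tight set.

Suppose $F$ is vertex-balanced. An *atom at $v$* is a set that is inclusion-minimal among the tight sets containing $v$. Let $s_v$ be the least number of edges in an atom at $v$, and let $s=\max_v s_v$.

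**Conjecture** (Johansson, Kahn and Vu [13, Conjecture 1.1]). The threshold for an $F$-factor is $n^{-1/m}(\log n)^{1/s}$ if $F$ is vertex-balanced, and $n^{-1/m}$ otherwise.

### Previous results

* **Order of the threshold.** Johansson, Kahn and Vu [13] proved the conjecture for strictly 1-balanced $F$, and up to a factor $n^{o(1)}$ for all $F$. The spread theorem of Frankston, Kahn, Narayanan and Park [7] gives the general bound $O(n^{-1/m}\log n)$. Gerke and McDowell [8], extending [1, 19], proved the conjecture for graphs that are not vertex-balanced. Apart from special families, the case of vertex-balanced $F$ that are not strictly 1-balanced remained open; see [3] and the introduction of [6].
* **Sharp thresholds.** Kahn [15] found the sharp threshold when $F$ is a single hyperedge (Shamir's problem). Couplings of Riordan [17] and Heckel [9] transferred this to cliques and to "nice" $F$. Burghart, Heckel, Kaufmann, Müller and Pasch [4] extended it to all strictly 1-balanced $F$.
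* **Hitting times.** The equality $\tau_{\rm fac}=\tau_{\rm cov}$ was known to hold whp for an edge [2], trees [16], a hyperedge [14], cliques [10] and nice $F$ [5]. These results do not cover all strictly 1-balanced graphs.

### New results

Let $F$ be vertex-balanced, and call $v$ *critical* if $s_v=s$. The *type* of an atom $A$ at $v$ is the isomorphism class of the rooted hypergraph $(F[A],v)$. For critical $v$, let $\mathcal A_v$ be the set of types of atoms at $v$ with exactly $s$ edges. Define
$$c_F=\min\Big\{\sum_{T\in\mathcal C}\frac1{\operatorname{aut}(T)}\ :\ \mathcal C\cap\mathcal A_v\ne\emptyset\text{ for every critical }v\Big\},$$
where $\mathcal C$ ranges over sets of types and $\operatorname{aut}(T)$ counts automorphisms fixing the root.

**Theorem 1.** *Let $F$ be vertex-balanced and let $p^*=n^{-1/m}(\log n/c_F)^{1/s}$. Then whp*
$$\tau_{\rm fac}=\tau_{\rm cov}=(1+o(1))\,p^*,$$
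*and the number of $F$-factors at this time is*
$$e^{o(n)}\left(\frac{r\,n^{r-1}(p^*)^f}{\operatorname{aut}(F)\,e^{r-1}}\right)^{n/r}.$$

For strictly 1-balanced $F$ we have $c_F=r/\operatorname{aut}(F)$, which recovers the threshold in [4]. For another example, let $F$ be $K_4$ with an extra vertex of degree two. Then $p^*=n^{-1/2}(4\log n)^{1/8}$.

The remaining case is much easier. It follows by combining the contraction idea of [8] with [7].

**Theorem 2.** *If $F$ is not vertex-balanced, there are a sequence $p^*=\Theta(n^{-1/m})$ and a constant $c>0$ such that whp $\tau_{\rm fac}=(1+o(1))p^*$ and $\tau_{\rm cov}\le n^{-1/m-c}$.*

Here $p^*$ is defined implicitly, and we do not claim that $p^*n^{1/m}$ converges.

**Corollary.** *The Johansson–Kahn–Vu conjecture holds for every graph and every uniform hypergraph $F$, and the threshold is always sharp. Moreover, $\tau_{\rm fac}=\tau_{\rm cov}$ whp if and only if $F$ is vertex-balanced.*

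Johansson, Kahn and Vu also suggested a stopping time version of their conjecture. It says that a factor appears once every vertex is covered and each vertex of $F$ can be played by at least $n/r$ vertices of the host. That time lies between $\tau_{\rm cov}$ and $\tau_{\rm fac}$, so Theorem 1 proves this version for all vertex-balanced $F$. It fails for the triangle with a pendant edge: both conditions hold whp when half the vertices lie in triangles, while a factor needs three quarters.

### Method

The main step is Theorem 3, which holds for every $F$. It says that a factor exists as soon as the few vertices of low robust $F$-degree can be covered disjointly. To prove it, we put a probability measure on nearly perfect $F$-matchings that penalises uncovered vertices, and show that a typical sample has none.

Three ideas come from [13, 14, 15]: comparing the numbers of factors left after deleting different vertex sets, deducing even usage of copies from a nearly maximal count, and using the independence of the edges at a deleted vertex. The measure replaces the edge-deletion martingale of those papers. As a result, only one elementary estimate in the proof of Theorem 3 needs a polynomially small failure probability, and we need no entropy inequality, coupling or conditioning on degrees. Weighting matchings by their defect is familiar from Jerrum and Sinclair [12]. Section 3.4 uses the deletion method of Rödl and Ruciński [18]. The covering estimates are in the spirit of [19, 20].

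## 2. Preliminaries

An *embedding* of $J$ in $G$ is an injection $V(J)\to V$ that takes edges to edges. From now on an $F$-matching is a set of embeddings with disjoint images. This multiplies the number of factors by $\operatorname{aut}(F)^{n/r}$. Write $N=n/r$.

For nonempty $S\subseteq V(F)$, put $\sigma(S)=|S|-1-e(S)/m\ge0$. If $p=Ln^{-1/m}$, then
$$n^{|S|-1}p^{e(S)}=n^{\sigma(S)}L^{e(S)}.\tag{1}$$
Since $m$ is rational, there is $\sigma_0\in(0,1]$ such that every positive number $i-j/m$ with $i,j\in\mathbb Z$ is at least $\sigma_0$.

For intersecting sets, $\sigma(S\cup S')+\sigma(S\cap S')\le\sigma(S)+\sigma(S')$. So two intersecting tight sets have a tight union, and their intersection is tight or a single vertex. Hence the maximal tight sets, which we call *blocks*, are disjoint. Also, distinct atoms at $v$ meet only in $v$.

We use the following standard inequalities [11, Chapter 2]. Let $(E_i)$ be an indexed family of nonempty edge sets, let $Q$ count the $i$ with $E_i\subseteq G_q$, and let $\mu=\mathbb EQ$. Let $\bar\Delta=\sum q^{|E_i\cup E_j|}$, summed over ordered pairs with $E_i\cap E_j\neq\emptyset$, and let $\Delta$ be the same sum restricted to $i\ne j$. Then $\operatorname{Var}Q\le\bar\Delta$. The inequalities of Janson and Harris give, for $a\ge0$,
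$$\mathbb P(Q\le\mu-a)\le e^{-a^2/(2\bar\Delta)},\qquad \prod_i(1-q^{|E_i|})\le\mathbb P(Q=0)\le e^{-\mu+\Delta}.\tag{2}$$

Until the end of Section 3, $F$ is arbitrary and $p=Ln^{-1/m}$, where $L\to\infty$ and $p\to0$. Call a fixed hypergraph $J$ *admissible* if it is a disjoint union of subhypergraphs of $F$. Put
$$\mu_J=n^{v(J)}p^{e(J)},\qquad D=n^{r-1}p^f=\mu_F/n.$$

**Lemma 2.1.** *Let $J,J'$ be admissible, and consider pairs consisting of an embedding of $J$ and an embedding of $J'$ in $G_{2p}$. The expected number of pairs whose images meet is $O(\mu_J\mu_{J'}/n)$. The expected number whose images share at least two vertices is $o(\mu_J\mu_{J'}/n)$.*

*Proof.* Pairs sharing $i\ge1$ vertices and $j$ edges contribute $O(\mu_J\mu_{J'}/(n^ip^j))$. Since $j\le m(i-1)$, we have $n^ip^j\ge nL^j$. If $i\ge2$ and $j=0$, then $n^ip^j\ge n^2$. ∎

**Lemma 2.2.**

(a) *Let $J$ be admissible and $\eta\to0$. Whp both of the following hold uniformly. Every set of at most $\eta n$ vertices meets only $o(\mu_J)$ embeddings of $J$ in $G_p$. For every family of at most $fn$ $k$-sets, only $o(\mu_J)$ embeddings of $J$ in $G_p$ have a member of the family inside their image.*

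(b) *There is $\xi\to0$ such that whp, for all $q\in[p,2p]$ and all $S\subseteq V$, the number of embeddings of $F$ in $G_q[S]$ is $\big((|S|/n)^r\pm\xi\big)n^rq^f$.*

*Proof.* (a) Let $d_J(T)$ count the embeddings whose image contains $T$. By Lemma 2.1,
$$\mathbb E\sum_{|T|=1}d_J(T)^2=O(\mu_J^2/n),\qquad \mathbb E\sum_{|T|=k}d_J(T)^2=o(\mu_J^2/n).$$
Apply Markov's inequality to these two sums, and then Cauchy–Schwarz.

(b) First fix $q/p\in[1,2]$ and $a>0$. Every family of potential embeddings of $F$ has $\bar\Delta=o(\mu_F^2/n)$, uniformly. Apply (2) to those inside $S$ and to those not inside $S$. Each count is at least its mean minus $a\mu_F$, except with probability $e^{-\omega(n)}$, so whp this holds for all $S$. By Chebyshev's inequality, whp the total count is within $a\mu_F$ of its mean. Subtracting gives the upper bound for every $S$. Finally, use monotonicity in $q$ with a fine finite grid of values of $q/p$, and let $a\to0$ slowly. ∎

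## 3. The completion theorem

Fix $\varepsilon>0$. The *robust degree* of a vertex $x$ is
$$d(x)=\min_{\substack{S\subseteq V\setminus\{x\}\\|S|\le\varepsilon\log n}}\#\{\text{embeddings of $F$ in $G_p$ whose image contains $x$ and avoids }S\}.$$
Let $W_\varepsilon=\{x:d(x)<\varepsilon D\}$. Let $\tau_\varepsilon$ be the least $q\ge p$ such that $G_q$ has an $F$-matching covering $W_\varepsilon$.

**Theorem 3.** *Suppose that whp $|W_\varepsilon|\le\sqrt n$ and $\tau_\varepsilon\le2p$. Then whp $G_{\tau_\varepsilon}$ has at least $e^{-o(n)}(rD/e^{r-1})^{N}$ $F$-factors.*

### 3.1 A measure on matchings

Take $\xi$ from Lemma 2.2(b). Choose $\eta\to0$ with $\eta\ge1/\log n$, $\eta^{r+1}\ge\xi$ and $\eta N\in\mathbb Z$. Put
$$\lambda=\eta^r,\qquad\kappa=\eta^{r-1}/2.$$

We randomise the degree cutoff, so that the exceptional set is stable under small changes to the hypergraph. Let $\zeta$ be uniform in $[\varepsilon/2,\varepsilon]$ and independent of the labels, and put
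$$W=\{x:d(x)<\zeta D\}\subseteq W_\varepsilon.$$
Let $\tau$ be the least $q\in[p,2p]$ such that $G_q$ has an $F$-matching covering $W$, with $\tau=2p$ if there is none. Whp $\tau\le\tau_\varepsilon$, so it suffices to find the factors in $G:=G_\tau$.

For $Z\subseteq V$, let $\Phi(Z)$ be the number of $F$-factors of $G-Z$, and put
$$\Psi(Z)=D^{|Z|/r}\,\Phi(Z).$$
Call $Z$ *allowed* if $Z\cap W=\emptyset$, $|Z|\le\eta n$ and $r$ divides $|Z|$. Define a probability measure on allowed sets by
$$\pi(Z)=\frac1\Xi\cdot\frac{\lambda^{|Z|/r}\,\Psi(Z)}{\binom n{|Z|}},$$
where $\Xi$ is the normalising constant. If $\Xi=0$, let $\pi$ be the zero measure.

Given $Z$, choose a uniformly random $F$-factor $M$ of $G-Z$. This makes $\pi$ a measure on those $F$-matchings of $G$ whose uncovered set $Z$ is allowed. The weight of such a matching depends only on $|Z|$. We shall prove that whp $\pi(Z=\emptyset)=1-o(1)$.

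Let $J_0$ be the disjoint union of $r-1$ copies of $F$. For $\mathbf v=(v_1,\dots,v_r)\in V(F)^r$, let $J_{\mathbf v}$ be the disjoint union of $F-v_1,\dots,F-v_r$. All these hypergraphs are admissible and have $r(r-1)$ vertices.

Let $\mathcal E$ be the event that Lemma 2.2(a) holds for these hypergraphs, that Lemma 2.2(b) holds, and that $G$ has an $F$-matching $M_0$ of size at most $\sqrt n$ covering $W$. Then $\mathcal E$ holds whp.

### 3.2 Most copies of $F$ lie in many factors

Put $D'=n^{r-1}\tau^f\in[D,2^fD]$ and $\Lambda=(rD'/e^{r-1})^N$. Call a set $Z$, allowed or not, *$\alpha$-ample* if $|Z|\le\alpha n$ and $\Psi(Z)\ge e^{-\alpha n}\Lambda$.

**Lemma 3.1.** *The following hold on $\mathcal E$, with uniform error terms.*

(a) *We have $\Xi>0$, and $\pi(Z\text{ is $\alpha$-ample})\ge1-2/n$ for some deterministic sequence $\alpha\to0$.*

(b) *Let $\alpha\to0$ be any sequence, and let $Z$ be $\alpha$-ample. Then all but $o(nD)$ embeddings $\varphi$ of $F$ in $G$ avoid $Z$ and satisfy $\Psi(Z\cup\operatorname{im}\varphi)\ge\eta\Psi(Z)$.*

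*Proof.* By Lemma 2.2(b), every set of $rj$ vertices contains $((j/N)^r\pm\xi)nD'$ embeddings. We also use
$$\prod_{j=1}^N(j/N)^r=e^{-n+o(n)},\qquad N'!=e^{o(n)}(N/e)^{N'}\quad\text{for }N'=N-o(n).$$

(a) Extend $M_0$ by one embedding at a time until $\eta n$ vertices remain. This takes $N'=(1-\eta)N-|M_0|$ steps. When $rj\ge\eta n$ vertices remain, there are at least $(1-\eta)(j/N)^rnD'$ choices. Dividing by $N'!$, we obtain at least $(erD')^{N'}e^{-n-o(n)}$ distinct matchings, each with an allowed uncovered set.

Since $D^{|M_0|}=e^{o(n)}$, the sum of $\Psi(Z)$ over allowed sets of size $\eta n$ is at least $e^{-o(n)}\Lambda$. Both $\lambda^{-\eta N}$ and $\binom n{\eta n}$ are $e^{o(n)}$, so $\Xi\ge e^{-o(n)}\Lambda$. Finally,
$$\sum_{Z\text{ allowed}}\lambda^{|Z|/r}\Big/\binom n{|Z|}\le2,$$
so the sets with $\Psi(Z)<\Xi/n$ have total measure at most $2/n$.

(b) By Lemma 2.2(b), only $o(nD)$ embeddings meet $Z$. Put $N'=N-|Z|/r$ and $b_j=((j/N)^r+\xi)nD'$. Since
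$$\sum_{j\le N}\log\big(1+\xi(N/j)^r\big)\le N\int_0^1\log(1+\xi y^{-r})\,dy=o(n),$$
we have
$$\frac{D^{|Z|/r}}{N'!}\prod_{j=1}^{N'}b_j=e^{o(n)}\Lambda.\tag{3}$$

Call an embedding $\varphi$ in $G-Z$ *rare* if $\Psi(Z\cup\operatorname{im}\varphi)<\eta\Psi(Z)$. Equivalently, it belongs to less than a fraction $\eta/D$ of the factors of $G-Z$. There are $O(nD)$ embeddings, so by Markov's inequality at least half of these factors contain only $O(\eta n)$ rare embeddings.

Suppose there are at least $\delta nD'$ rare embeddings, for a fixed $\delta\in(0,1)$. We count the factors with $O(\eta n)$ rare embeddings, together with an ordering of their members. There are $e^{o(n)}$ choices for the positions of the rare members. Now choose the members in order.

When $rj$ vertices remain, there are at most $b_j$ choices. If $(j/N)^r\ge1-\delta/4$, then at most $(\delta/4+2\xi)nD'$ embeddings of $F$ in $G$ fail to lie in the remaining set. So at least $\delta nD'/2$ rare embeddings lie in it, and a non-rare position has at most $(1-\delta/3)b_j$ choices.

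There are $\Omega(n)$ such non-rare positions. By (3), $\Psi(Z)\le e^{-\Omega(n)}\Lambda$, which contradicts ampleness for large $n$. ∎

### 3.3 Transfer to other configurations

Let $|Y|=r(r-1)$. Say that $Y$ is *$\theta$-light for $Z$* if $Y\cap Z\neq\emptyset$ or $\Psi(Z\cup Y)<\theta\Psi(Z)$.

Lemma 3.1 implies that few copies of $J_0$ have a light vertex set. The next lemma shows that it hardly matters which hypergraph the set $Y$ spans.

**Lemma 3.2.** *For each $\mathbf v$, whp the following holds with $\pi$-probability $1-o(1)$: only $o(\mu_{J_{\mathbf v}})$ embeddings of $J_{\mathbf v}$ in $G_p$ have an image that is $\kappa$-light for $Z$.*

*Proof.* Let $J$ be $J_0$ or one of the $J_{\mathbf v}$. For random variables $g(Y)\in[0,1]$, indexed by the sets $Y$ of size $r(r-1)$, put
$$\langle g\rangle_J=\mu_J^{-1}\,\mathbb E\sum_\psi g(\operatorname{im}\psi),$$
where $\psi$ runs over the embeddings of $J$ in $G_p$. By Lemma 2.1, the number of these embeddings has second moment $O(\mu_J^2)$. Hence the complement of $\mathcal E$ contributes $o(1)$ to $\langle g\rangle_J$.

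Let $g_\theta(Y)=\pi(Y\text{ is $\theta$-light for }Z)$. By Markov's inequality, it suffices to prove $\langle g_\kappa\rangle_{J_{\mathbf v}}=o(1)$.

If $\varphi$ satisfies the conclusion of Lemma 3.1(b), then $Z\cup\operatorname{im}\varphi$ is $\alpha'$-ample, where $\alpha'=\alpha+(r+\log(1/\eta))/n\to0$. So we may apply Lemma 3.1(a), and then Lemma 3.1(b) $r-1$ times. Since $\mu_{J_0}=(nD)^{r-1}$ and $2\kappa=\eta^{r-1}$, this gives
$$\langle g_{2\kappa}\rangle_{J_0}=o(1).\tag{4}$$

**Erasing the edges inside $Y$.** Replace the labels of all $k$-subsets of $Y$ by $\infty$, keep $\zeta$, and repeat all our definitions. Denote the resulting objects by $d^Y,W^Y,\tau^Y,\Psi^Y,\pi^Y$. Let $\tilde g(Y)$ be the value of $g_{2\kappa}(Y)$ for the modified labels.

A fixed injection with image $Y$ embeds $J$ in $G_p$ with probability $p^{e(J)}$, independently of $\tilde g(Y)$. Therefore
$$\langle\tilde g\rangle_{J_{\mathbf v}}=\langle\tilde g\rangle_{J_0}.\tag{5}$$

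If $\Xi>0$, $W^Y=W$ and $\tau^Y=\tau$, let $\rho(Y)$ be the $\pi$-probability that $M$ uses an edge inside $Y$. Otherwise put $\rho(Y)=1$. We claim that
$$\tilde g\le g_{2\kappa}+\rho,\qquad g_\kappa\le\tilde g+3\rho.\tag{6}$$

We may assume $\rho<1$. Then $\pi^Y$ is $\pi$ conditioned on using no edge inside $Y$, so the two measures are at total variation distance $\rho$. Also $\Psi^Y(Z\cup Y)=\Psi(Z\cup Y)$ and $\Psi^Y(Z)\le\Psi(Z)$. So if $Y$ is $2\kappa$-light for $Z$ after the modification, it was $2\kappa$-light before. This gives the first inequality.

For the second, note that the $\pi$-mean of $1-\Psi^Y(Z)/\Psi(Z)$ is $\rho$. So $\Psi^Y(Z)\ge\Psi(Z)/2$ outside a set of measure at most $2\rho$. For such $Z$, if $Y$ is $\kappa$-light before the modification, then it is $2\kappa$-light after it. This proves (6).

By (4)–(6), it remains to show that $\langle\rho\rangle_J=o(1)$ for each of our hypergraphs $J$. There are three contributions.

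*The set $W$ changes.* Let $K(Y)$ count the embeddings of $F$ in $G_p$ with at least two vertices in $Y$. Only these can be destroyed, so $d^Y\le d$ and $\sum_x(d(x)-d^Y(x))\le rK(Y)$. Given the labels, the probability over $\zeta$ that $W^Y\ne W$ is therefore at most $2rK(Y)/(\varepsilon D)$. By Lemma 2.1, $\mathbb E\sum_\psi K(\operatorname{im}\psi)=o(\mu_JD)$. So this contribution is $o(1)$.

*The set $W$ is unchanged but $\tau$ changes.* On $\mathcal E$, this forces $Y$ to meet $M_0$. By Lemma 2.2(a), that happens for only $o(\mu_J)$ embeddings.

*The matching $M$ uses an edge inside $Y$.* Each $M$ has at most $fn$ edges. On $\mathcal E$, Lemma 2.2(a) shows that for every $M$ this happens for only $o(\mu_J)$ embeddings. Now average over $M$. ∎

### 3.4 Covering $r$ more vertices

In this subsection "light" means $\kappa$-light for $Z$. Call $Z$ *$\delta$-flexible* if, for every $\mathbf v$, at most $\delta\mu_{J_{\mathbf v}}$ embeddings of $J_{\mathbf v}$ in $G_p$ have a light image. Put $c=(\varepsilon/2)^r/4$.

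**Lemma 3.3.** *There is a constant $\delta>0$ such that whp the following holds. For every nonempty, allowed, $\delta$-flexible set $Z$, at least a quarter of the $r$-subsets $R$ of $Z$ satisfy*
$$\Psi(Z\setminus R)\ge c\kappa\,\Psi(Z).\tag{7}$$

*Proof.* Put
$$\ell=\lfloor\varepsilon\log n/r\rfloor,\qquad \ell'=\lfloor\ell/(8r^3)\rfloor,\qquad\beta=1/(32r^3).$$

**Step 1: well-spread families of copies.** Every $x\notin W$ has a family $\mathcal F_x$ of at least $\varepsilon D/2$ embeddings of $F$ in $G_p$ containing $x$, such that each other vertex lies in at most a fraction $1/\ell$ of them.

To build it, repeatedly add a batch of $\ell$ new embeddings whose images pairwise meet exactly in $x$. Within a batch we need to avoid at most $r\ell\le\varepsilon\log n$ vertices, and $d(x)\ge\varepsilon D/2$. So a new batch can be chosen greedily whenever the earlier batches contain fewer than $\varepsilon D/2$ embeddings in total.

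**Step 2: few light frames.** A *configuration* consists of a nonempty set $Z$ of size divisible by $r$, together with $b=\lceil\beta|Z|\rceil$ disjoint ordered $r$-subsets $R_1,\dots,R_b$ of $Z$. Write $X=\bigcup_i R_i$.

A *frame* at $R_i=(x_1,\dots,x_r)$ is a tuple $(\varphi_1,\dots,\varphi_r)$ of embeddings of $F$ in $G_p$, with disjoint images, such that $X\cap\operatorname{im}\varphi_j=\{x_j\}$ for each $j$. Its *base* is the set $\bigcup_j\operatorname{im}\varphi_j\setminus X$, which has size $r(r-1)$. A frame is light if its base is light.

Call the index $i$ *good* if there is a set $S_i\subseteq V\setminus X$ of size at most $r^2\ell'$ such that at most $cD^r$ light frames at $R_i$ avoid $S_i$. We claim that, for small enough $\delta$, whp
$$\text{in every configuration with $Z$ $\delta$-flexible, at least $b/2$ indices are good.}\tag{8}$$

Fix a configuration, and condition on the labels of all $k$-sets disjoint from $X$. The family of light sets is determined by $Z$ and $G-Z$. Since $G-Z=G_q-Z$ for some $q$, the conditioning leaves at most $n^k$ possibilities for this family. Fix one possibility $\mathcal L$, and for now interpret "light" and "good" using $\mathcal L$. We need only consider those $\mathcal L$ such that, for each $\mathbf v$, at most $\delta\mu_{J_{\mathbf v}}$ embeddings of $J_{\mathbf v}$ in $G_p-X$ have their image in $\mathcal L$. This condition depends only on the exposed labels.

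A potential light frame at $R_i$ is specified by the roles $\mathbf v$ of $x_1,\dots,x_r$ and by one such embedding. It needs $rf-e(J_{\mathbf v})$ unexposed edges. So the conditional expected number of light frames at $R_i$ is at most
$$\sum_{\mathbf v}\delta\mu_{J_{\mathbf v}}\,p^{rf-e(J_{\mathbf v})}=r^r\delta D^r.$$
Frames with disjoint bases need disjoint sets of edges. Hence the expected number of sequences of $\ell'$ light frames at $R_i$ with pairwise disjoint bases is at most $(r^r\delta D^r)^{\ell'}$.

If $i$ is not good, greedy choice gives at least $(cD^r)^{\ell'}$ such sequences. So $i$ fails to be good with probability at most $(r^r\delta/c)^{\ell'}$. Since $\ell'=\Theta(\log n)$, we can choose the constant $\delta$ to make this at most $n^{-C}$, where $C=2(1/\beta+r+k+1)$.

Whether $i$ is good depends only on the $k$-sets that meet $X$ in a single vertex, lying in $R_i$. So these events are conditionally independent for different $i$. There are at most $n^{b/\beta+rb}$ configurations with a given value of $b$. Thus (8) fails with probability at most
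$$\sum_{b\ge1}n^{b/\beta+rb}\cdot n^k\cdot2^b\,n^{-Cb/2}\le\sum_{b\ge1}(2/n)^b=o(1).$$

**Step 3: many frames that are not light.** Assume (8), and fix a nonempty, allowed, $\delta$-flexible set $Z$. Choose $R_1,\dots,R_b$ uniformly at random. For $R_i=(x_1,\dots,x_r)$, put $\mathcal T_i=\mathcal F_{x_1}\times\dots\times\mathcal F_{x_r}$. This is defined because $Z\cap W=\emptyset$, and $|\mathcal T_i|\ge4cD^r$.

Given $R_i$, each vertex outside $R_i$ lies in $X$ with probability at most $2r\beta$. So the expected fraction of tuples in $\mathcal T_i$ that meet $X\setminus R_i$ is at most $2r^3\beta=1/16$. With probability at least $3/4$, this fraction is at most $1/4$. By (8), the expected number of good indices for which the fraction is at most $1/4$ is at least $b/4$.

Take such an index $i$. By Step 1, the fraction of tuples in $\mathcal T_i$ that meet $S_i$ is at most $r^3\ell'/\ell\le1/8$. Also by Step 1, the fraction with two intersecting images is $O(1/\ell)$. So at least half of the tuples are frames avoiding $S_i$. At most $cD^r$ of these are light, which leaves at least $cD^r$ frames at $R_i$ that are not light.

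Such a frame has a base $Y$ disjoint from $Z$. Together with any factor of $G-(Z\cup Y)$, it forms a factor of $G-(Z\setminus R_i)$, and different choices give different factors. Hence
$$\Phi(Z\setminus R_i)\ge cD^r\cdot\kappa D^{-(r-1)}\Phi(Z),$$
which is (7) for $R_i$. Each $R_i$ is a uniformly random $r$-subset of $Z$, so at least a quarter of all $r$-subsets satisfy (7). ∎

### 3.5 Proof of Theorem 3

Take $\delta$ from Lemma 3.3, and assume that $\mathcal E$ and the conclusions of Lemmas 3.2 and 3.3 hold. For $u\ge r$, sum (7) over all pairs $(Z,R)$ that satisfy it, with $Z$ allowed, $\delta$-flexible and of size $u$. With both sums over allowed sets, this gives
$$\frac{c\kappa}4\binom ur\sum_{\substack{|Z|=u\\ Z\ \delta\text{-flexible}}}\Psi(Z)\le\binom{n-u+r}r\sum_{|Z'|=u-r}\Psi(Z').$$
Since $\binom nu\binom ur=\binom n{u-r}\binom{n-u+r}r$, it follows that
$$\pi(|Z|=u,\ Z\text{ is $\delta$-flexible})\le\frac{4\lambda}{c\kappa}\,\pi(|Z|=u-r)=\frac{8\eta}{c}\,\pi(|Z|=u-r).$$

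By Lemma 3.2, $Z$ is $\delta$-flexible with $\pi$-probability $1-o(1)$. Summing over $u$ therefore gives $\pi(Z\neq\emptyset)=o(1)$. By Lemma 3.1(a), the empty set must then be $\alpha$-ample. That is, $G$ has $\Phi(\emptyset)\ge e^{-o(n)}\Lambda$ factors. Since $D'\ge D$, the theorem follows. ∎

## 4. Vertex-balanced hypergraphs

In this section $F$ is vertex-balanced and $p=Ln^{-1/m}$, where
$$c_FL^s=a\log n$$
for a constant $a>0$.

A *copy at $x$* of a type $T$ is a subhypergraph of the complete hypergraph on $V$ that is isomorphic to $T$, with root $x$. Its *interior* is its vertex set minus $x$. By (1), the expected number of copies of $T$ at $x$ in $G_p$ is $(1+o(1))L^{e(T)}/\operatorname{aut}(T)$.

**Lemma 4.1.** *Let $q=\Theta(p)$ and $|X|\le2$. Let $\mathcal P$ be any family of copies of atom types with at most $s$ edges, rooted at vertices of $X$. Let $\mu$ be the expected number of its members in $G_q$. Then, uniformly in $\mathcal P$, the probability that none is present is $(1+o(1))e^{-\mu}$.*

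*Proof.* We have $\mu q=o(1)$, so by (2) it suffices to show $\Delta=o(1)$. Consider pairs of distinct members sharing $i$ vertices and $j\ge1$ edges.

Pairs with different roots contribute $O(L^{2s}/(n^iq^j))=O(L^{2s}/n)$. For a pair with the same root, the intersection is a proper subhypergraph of one of the two members and contains the root. Minimality of atoms gives $j<m(i-1)$. So these pairs contribute $O(L^{2s}/(n^{i-1}q^j))=O(L^{2s}n^{-\sigma_0})$. ∎

**Lemma 4.2.** *If $a<1$, then whp some vertex of $G_p$ lies in no copy of $F$.*

*Proof.* Take a set $\mathcal C$ attaining the minimum in the definition of $c_F$. For each non-critical $v$, add the type of an atom at $v$ with fewer than $s$ edges. A vertex with no copy of any of these types rooted at it lies in no copy of $F$.

The expected number of such copies at a given vertex is $\mu=(a+o(1))\log n$. By Lemma 4.1, the number of vertices with no such copy has mean $(1+o(1))ne^{-\mu}\to\infty$ and second factorial moment $(1+o(1))(ne^{-\mu})^2$. Apply Chebyshev's inequality. ∎

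**Lemma 4.3.** *For every $a'<a$ there is $\varepsilon>0$ such that, for large $n$ and $|X|\in\{1,2\}$,*
$$\mathbb P(X\subseteq W_\varepsilon)\le n^{-a'|X|}.$$

*Proof.* Let $\gamma>0$ be a small constant and let $h=\lceil\gamma\log n\rceil$. We may assume $G_p\supseteq G'\cup G''$, where $G'$ and $G''$ are independent binomial random hypergraphs of densities $(1-\gamma)p$ and $\gamma p$.

Call a type *abundant at $x$* if $G'$ contains $2rh$ copies of it at $x$ with disjoint interiors. Call $x$ *supplied* if, for some critical $v$, every type in $\mathcal A_v$ is abundant at $x$.

**Step 1: some vertex of $X$ is likely to be supplied.** Suppose none is. Then for each $x\in X$ there is a set $\mathcal C_x$ of $s$-edge types, none abundant at $x$, that meets every $\mathcal A_v$. Fix one of the $O(1)$ choices of these sets.

Let $\mathcal P$ consist of the copies with a root $x\in X$, type in $\mathcal C_x$, and interior disjoint from $X$. The expected number $\mu$ of members of $\mathcal P$ in $G'$ is $O(\log n)$. By the definition of $c_F$,
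$$\mu\ge(1-o(1))(1-\gamma)^sa|X|\log n.$$

A maximal family of present members with disjoint interiors has size at most some $j_0=\Theta(\gamma\log n)$. The members of any fixed interior-disjoint family are edge-disjoint. They are also edge-disjoint from every member of $\mathcal P$ that avoids their interiors, and the expected number of those members is $\mu-o(1)$. Maximality says that none of those is present. By Lemma 4.1, the probability that a maximal family of size at most $j_0$ exists is at most
$$(1+o(1))e^{-\mu}\sum_{j\le j_0}\frac{\mu^j}{j!}\le(1+o(1))e^{-\mu}\Big(\frac{e\mu}{j_0}\Big)^{j_0}=e^{-\mu}\,n^{O(\gamma\log(1/\gamma))}.$$
For small enough $\gamma$, this is $o(n^{-a'|X|})$.

**Step 2: a supplied vertex lies in $W_\varepsilon$ with probability $n^{-\omega(1)}$.** Condition on $G'$, and suppose $x$ is supplied through the critical vertex $v$. Let $A_1,\dots,A_g$ be the atoms at $v$ with $s$ edges, and let $A$ be their union. Recall that they pairwise meet only in $v$.

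Greedily choose $2h$ embeddings of each $F[A_i]$ in $G'$ that send $v$ to $x$, so that all $2gh$ interiors are disjoint. A *selection* consists of $h$ of these embeddings for each $i$, together with a set $U$ of $\lfloor n/2\rfloor$ vertices avoiding $x$ and all $2gh$ interiors.

Fix a selection. Consider the injections $\varphi:V(F)\to V$ that agree on each $A_i$ with a selected embedding and map $V(F)\setminus A$ into $U$. Call an edge of $F$ *outer* if it lies inside no $A_i$. Let $Q$ count those $\varphi$ that map all outer edges into $G''$. Each of them embeds $F$ in $G_p$. Since $h=\Theta(n^{|A_i|-1}p^s)$,
$$\mathbb EQ=\Theta\big(h^gn^{r-|A|}p^{f-gs}\big)=\Theta(D).$$
Choose $\varepsilon\le\gamma$ so that $\varepsilon D\le\mathbb EQ/2$ for every critical $v$.

If there are no outer edges, then $Q$ is deterministic. Otherwise we bound $\bar\Delta$. Suppose $\varphi$ and $\varphi'$ need a common edge of $G''$, and put $S=\varphi'^{-1}(\operatorname{im}\varphi)$. Then $S$ contains $v$ and an outer edge, and each $A_i$ either lies in $S$ or meets it only in $v$.

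Suppose $g'$ of the $A_i$ do not lie in $S$. Given $\varphi$ and $S$, there are $O(h^{g'}n^{r-|A\cup S|})$ choices of $\varphi'$. Each needs at least $f-e(S)-g's$ further edges of $G''$. By (1), the pairs with this $S$ contribute
$$O\big(D\cdot n^{r-|S|}p^{f-e(S)}\big)=O\big(D^2n^{-\sigma(S)}L^{-e(S)}\big)$$
to $\bar\Delta$.

If $S$ is not tight, then $\sigma(S)\ge\sigma_0$. If $S$ is tight, it contains an atom at $v$. Since $v$ is critical, this atom either has more than $s$ edges or is one of the $A_i$. As $S$ contains an outer edge, $e(S)\ge s+1$ in both cases. Hence $\bar\Delta=O(D^2/L^{s+1})$, and (2) gives
$$\mathbb P(Q<\varepsilon D)\le e^{-\Omega(L^{s+1})}=n^{-\omega(1)}.$$

If $x\in W_\varepsilon$, some set of at most $\varepsilon\log n\le h$ vertices witnesses this. A uniformly random selection avoids that set with probability at least $4^{-gh}3^{-h}=n^{-O(1)}$, and then $Q<\varepsilon D$. Averaging over selections gives $\mathbb P(x\in W_\varepsilon\mid G')=n^{-\omega(1)}$. Together with Step 1, this proves the lemma. ∎

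**Lemma 4.4.** *Fix $0<\gamma\le\sigma_0/10$ and let $a=1-\gamma$. Take $\varepsilon$ from Lemma 4.3 with $a'=1-2\gamma$. Then whp $|W_\varepsilon|\le n^{3\gamma}$. Moreover, whp, for every $q\in[p,2p]$ with $q\ge\tau_{\rm cov}$, the hypergraph $G_q$ has an $F$-matching covering $W_\varepsilon$.*

*Proof.* The size bound follows from Markov's inequality. We establish two further properties, each of which holds whp.

(i) *There are no distinct $x,y\in W_\varepsilon$, blocks $B,B'$, and embeddings of $F[B]$ and $F[B']$ in $G_{2p}$ whose images intersect and contain $x$ and $y$ respectively.*

By Lemma 2.1 and (1), the expected number of intersecting pairs of embedded blocks is $n^{1+o(1)}$. The presence of a given pair is a decreasing event in the labels, while $\{x,y\}\subseteq W_\varepsilon$ is an increasing event. By Harris's inequality and Lemma 4.3, the expected number of violations is at most $n^{1-2(1-2\gamma)+o(1)}=o(1)$.

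(ii) *For every block $B$ and every set $U$ of at most $n^{4\gamma}$ vertices, each injection $B\to V$ extends to an injection of $V(F)$ whose new vertices avoid $U$ and which maps all edges not inside $B$ into $G_p$.*

This is trivial if there are no such edges. Otherwise fix $B$, $U$ and the injection, and let $\mu$ be the expected number of extensions. Two extensions that need a common edge overlap in a set $S\supsetneq B$, which is not tight. Since
$$n^{|S|-|B|}p^{e(S)-e(B)}\ge n^{\sigma(S)}\ge n^{\sigma_0},$$
we have $\bar\Delta=O(\mu^2n^{-\sigma_0})$. By (2), the failure probability is $\exp(-\Omega(n^{\sigma_0}))$. There are only $\exp(O(n^{4\gamma}\log n))$ choices to consider, so (ii) holds whp.

Now let $q\in[p,2p]$ with $q\ge\tau_{\rm cov}$. The blocks partition $V(F)$, so each $x\in W_\varepsilon$ lies in an embedded block in $G_q$. Choose one for each $x$. They are disjoint by (i). Using (ii), extend them one at a time to embeddings of $F$, taking $U$ to be the set of all vertices used so far, including all the chosen blocks. ∎

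**Proof of Theorem 1.** If $a>1$, then Lemma 4.3 with $1<a'<a$ shows that whp $W_\varepsilon=\emptyset$, so every vertex is covered. Together with Lemma 4.2, this gives $\tau_{\rm cov}=(1+o(1))p^*$ whp.

Now take $\gamma$, $\varepsilon$ and $p=(1-\gamma)^{1/s}p^*$ as in Lemma 4.4. Whp $p<\tau_{\rm cov}\le2p$. By Lemma 4.4, whp $|W_\varepsilon|\le\sqrt n$ and $\tau_\varepsilon\le\tau_{\rm cov}$. Theorem 3 now gives, whp,
$$\tau_{\rm fac}\le\tau_\varepsilon\le\tau_{\rm cov}\le\tau_{\rm fac}.$$

Since $\gamma$ may be arbitrarily small, Theorem 3 also gives the lower bound on the number of factors, after division by $\operatorname{aut}(F)^N$. For the upper bound, the expected number of unlabelled factors in $G_q$ is $n!\,q^{fN}/(N!\operatorname{aut}(F)^N)$. Apply Markov's inequality at $q=(1+\gamma)p^*$ and let $\gamma\to0$. ∎

## 5. Proof of Theorem 2

Suppose that $v\in V(F)$ lies in no tight set.

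**Covering.** Let $q=n^{-1/m-\sigma_0/(2f)}$. By (1), every $S\ni v$ with $|S|\ge2$ satisfies $n^{|S|-1}q^{e(S)}\ge n^{\sigma_0/2}$. So the embeddings sending $v$ to a given vertex have $\bar\Delta=O(\mu^2n^{-\sigma_0/2})$. By (2) and a union bound, whp $\tau_{\rm cov}\le q$.

**Packing the blocks.** Let $F_0$ be the disjoint union of the hypergraphs $F[B]$ over all blocks $B$. It has $r_0<r$ vertices. Put $\rho=(1-r_0/r)/2$, and let $\nu(q)$ be the largest size of an $F_0$-matching in $G_q$. Changing the edges at one vertex changes $\nu$ by at most one. So Azuma's inequality gives $\nu(q)=\mathbb E\nu(q)+o(n)$ whp. Define $p^*$ by $\mathbb E\nu(p^*)=N$.

Let $q=an^{-1/m}$ with $a>0$ fixed. By (2) and the computation in Lemma 2.1, a fixed set of at least $\rho n$ vertices contains no copy of $F_0$ with probability at most $e^{-c(a)n}$. Here $c(a)>0$, and $c(a)\to\infty$ as $a\to\infty$.

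For large $a$, whp every such set contains a copy, so $\nu(q)\ge(1-\rho)n/r_0=N+\Omega(n)$. On the other hand, $\mathbb E\nu(q)\le na^{e(B)}$ for any block $B$. Thus $p^*=\Theta(n^{-1/m})$.

For any fixed $a>0$, a fixed set of at least $3\rho n/2$ vertices whp contains $\Omega(n)$ disjoint copies of $F_0$. This follows from the same bound, by a union bound over small linear sets of deleted vertices. Consequently, if $\nu=N+o(n)$, then adding an independent random hypergraph of density $\gamma p^*$ increases $\nu$ by $\Omega(n)$ whp, for every fixed $\gamma>0$.

It follows that $\nu((1+\gamma)p^*)\ge N$ whp. It also follows that $\mathbb E\nu((1-\gamma)p^*)\le N-\Omega(n)$, since otherwise $\mathbb E\nu(p^*)>N$ along a subsequence. So whp $G_{(1-\gamma)p^*}$ has no $F$-factor.

**Joining the blocks.** Fix an $F_0$-matching of size $N$. It remains to complete it to an $F$-factor using an independent random hypergraph of density $o(p^*)$.

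The *parts* of $F$ are its blocks and the single vertices outside them. An edge is *crossing* if it lies inside no part. We may assume that crossing edges exist. A union of $j\ge2$ parts is not tight, so it spans fewer than $m(j-1)$ crossing edges. Hence it spans at most $m'(j-1)$, for a constant $m'\in(0,m)$.

Distribute the uncovered vertices so that $V$ is partitioned into $N$ embedded copies of each part. Number the copies of each part by an independent uniformly random bijection with $[N]$. The copies with a given number define an injection of $V(F)$. Let $H$ be the set of images of crossing edges under these $N$ injections. Adding any possible value of $H$ completes an $F$-factor.

Let $E$ be a nonempty edge set with $\mathbb P(E\subseteq H)>0$. Suppose $E$ meets $j$ copies of parts and joins them into $i$ connected components. Then $j\ge2i$ and $|E|\le m'(j-i)$. If $E\subseteq H$, all copies in a component have the same number. Since $N(N-1)\cdots(N-t+1)\ge(N/e)^t$ for $t\le N$,
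$$\mathbb P(E\subseteq H)\le N^i(e/N)^j\le(e^2/N)^{j-i}\le(e^2/N)^{|E|/m'}.$$

We use the spread theorem of [7] in the following form. Suppose a random set $H$ of at most $\ell$ elements satisfies $\mathbb P(E\subseteq H)\le\theta^{|E|}$ for all $E$. Then a binomial random set of density $K\theta\log\ell$ contains some possible value of $H$ with probability tending to one as $\ell\to\infty$, where $K$ is an absolute constant.

Here $\ell=O(n)$, so density $O(n^{-1/m'}\log n)=o(p^*)$ suffices. Therefore $\tau_{\rm fac}=(1+o(1))p^*$ whp. ∎

## References

1. N. Alon and R. Yuster, Threshold functions for $H$-factors, *Combin. Probab. Comput.* 2 (1993), 137–144.
2. B. Bollobás and A. Thomason, Random graphs of small order, in *Random Graphs '83*, North-Holland, 1985, 47–97.
3. J. Böttcher, Large-scale structures in random graphs, arXiv:1702.02648.
4. F. Burghart, A. Heckel, M. Kaufmann, N. Müller and M. Pasch, Sharp thresholds for factors in random graphs, arXiv:2411.14138.
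5. F. Burghart, M. Kaufmann, N. Müller and M. Pasch, The hitting time of nice factors, arXiv:2409.17764.
6. Y. Chang, J. Han, P. Morris and L. Sun, Clique-factors in randomly perturbed hypergraphs, arXiv:2610.41340.
7. K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, *Ann. of Math.* 194 (2021), 475–495.
8. S. Gerke and A. McDowell, Nonvertex-balanced factors in random graphs, *J. Graph Theory* 78 (2015), 269–286.
9. A. Heckel, Random triangles in random graphs, *Random Structures Algorithms* 59 (2021), 616–621.
10. A. Heckel, M. Kaufmann, N. Müller and M. Pasch, The hitting time of clique factors, *Random Structures Algorithms* 65 (2024), 275–312.
11. S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.
12. M. Jerrum and A. Sinclair, Approximating the permanent, *SIAM J. Comput.* 18 (1989), 1149–1178.
13. A. Johansson, J. Kahn and V. Vu, Factors in random graphs, *Random Structures Algorithms* 33 (2008), 1–28.
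14. J. Kahn, Hitting times for Shamir's problem, *Trans. Amer. Math. Soc.* 375 (2022), 627–668.
15. J. Kahn, Asymptotics for Shamir's problem, *Adv. Math.* 422 (2023), 109019.
16. T. Łuczak and A. Ruciński, Tree-matchings in graph processes, *SIAM J. Discrete Math.* 4 (1991), 107–120.
17. O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, *Random Structures Algorithms* 61 (2022), 619–637.
18. V. Rödl and A. Ruciński, Threshold functions for Ramsey properties, *J. Amer. Math. Soc.* 8 (1995), 917–942.
19. A. Ruciński, Matching and covering the vertices of a random graph by copies of a given graph, *Discrete Math.* 105 (1992), 185–197.
20. J. Spencer, Threshold functions for extension statements, *J. Combin. Theory Ser. A* 53 (1990), 286–305.
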